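\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\FF}{{\boldsymbol F}}
\newcommand{\g}{{\bf g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{{\rm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Entropy Dissipation at Points of Continuity]{Kruzhkov Entropies, Standing Shocks\\ and Dissipation at Points of Continuity\\ for the Multidimensional Burgers Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

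\begin{abstract}
For a bounded entropy solution of a scalar conservation law in one space dimension, the dissipation of every convex entropy is concentrated on a rectifiable set. We prove that this is false in high dimension, already for the Burgers equation without a source term. There is a bounded entropy solution for which the dissipation of the Kruzhkov entropy $|u|$ charges a compact set of points of continuity, and this part of the dissipation vanishes on every rectifiable hypersurface. The same failure occurs for every convex entropy that is not of class $C^1$. Thus the jumps of the normal traces of an entropy field across shocks need not account for the production in its balance law. The solution is the limit of a cascade of standing shocks whose amplitudes tend to zero while their total dissipation stays almost constant. The concentration problem for smooth entropies is not decided here.
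\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a bounded entropy solution of
\begin{equation}\label{eq:scl}
\partial_tu+\dv_x{\bf f}(u)=0\qquad\text{for }(t,x)\in\R_+\times\R^d .
\end{equation}
For each convex entropy $\eta$ with flux ${\bf q}$, the pair $(\eta(u),{\bf q}(u))$ is a divergence-measure field, with dissipation measure
\begin{equation}\label{eq:sigma}
\sigma_\eta:=-\dv_{t,x}(\eta(u),{\bf q}(u))\ge0 .
\end{equation}
Chen--Frid \cite{CF} proposed to study entropy solutions through these fields. Chen--Irving--Torres \cite[\S12]{CIT} identify $\sigma_\eta$ with the production in a balance law whose Cauchy flux is the normal trace of the field. The part of $\sigma_\eta$ carried by a shock is then the difference of two normal traces.

The basic structural question is whether these jumps make up all of $\sigma_\eta$. They do if $u\in BV$, and they do for every bounded entropy solution if $d=1$. In several dimensions, with a genuinely nonlinear flux, the question goes back to De Lellis--Otto--Westdickenberg \cite{DOW}.

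We give a negative answer for the Kruzhkov entropies $|u-k|$ and the Burgers equation
\begin{equation}\label{eq:burgers}
\partial_tu+\partial_{x_1}(u^2)+\partial_{x_2}(u^3)+\cdots+\partial_{x_d}(u^{d+1})=0,
\end{equation}
when $d$ is large. The flux is polynomial, and it satisfies the nondegeneracy condition of Lions--Perthame--Tadmor \cite{LPT} with the best possible exponent $1/d$. There is no source term, and the solution satisfies all the entropy inequalities. The results are stated in \S\ref{sec:statements}.

The construction uses only the even powers in \eqref{eq:burgers}. For an even flux, a jump from $-a$ to $a$ satisfies the Rankine--Hugoniot condition across any stationary surface. We corrugate such a shock until the entropy condition becomes an equality at two intermediate states $\pm b$. The shock can then split into three. The middle one joins $-b$ to $b$, is again stationary, and dissipates $|u|$ at the same rate. The process can therefore be repeated.

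The difficulty is to keep the three shocks apart. The outer two travel across the corrugations in a time comparable to the wavelength, and the wavelength tends to zero along the cascade. We let two further pairs of very weak shocks sustain the splitting. Being weak, they use up the structure stored in the initial data only slowly. We never compute the resulting solution. We trap it between piecewise constant barriers whose middle jumps coincide exactly.

In \S\ref{sec:main} we review earlier work and state the theorems. The comparison tools are collected in \S\ref{sec:tools}, and the corrugations are built in \S\ref{sec:slopes}. The splitting theorem is proved in \S\ref{sec:profile}--\S\ref{sec:barriers}, and it is iterated in \S\ref{sec:cascade}.

\section{Entropy Dissipation Measures: Main Results and Connections}\label{sec:main}

\subsection{Preliminary notions}
A convex entropy pair consists of a convex function $\eta:\R\to\R$ and a locally Lipschitz ${\bf q}$ with ${\bf q}'=\eta'{\bf f}'$ {\it a.e.} A bounded function $u\in C([0,\infty);L^1_{\rm loc})$ is an entropy solution if \eqref{eq:sigma} holds for all such pairs. By Kruzhkov's theorem \cite{Kr}, each bounded datum has a unique entropy solution. The solution map preserves order, has finite speed of propagation, and is continuous in $L^1_{\rm loc}$ on bounded sets of data.

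For $k\in\R$ we write $\sigma_k$ for the dissipation of $|u-k|$. With $\FF(v)=(v,{\bf f}(v))$,
\[
\sigma_k=-\dv_{t,x}\FF_k(u),\qquad \FF_k(v):=\sgn(v-k)\big(\FF(v)-\FF(k)\big).
\]
We say that $u$ is \emph{continuous at $(t,x)$ with value $k$} if $\|u-k\|_{L^\infty(B_r(t,x))}\to0$ as $r\to0$.

\subsection{Connections to earlier work}
For $BV$ solutions, Vol'pert's chain rule \cite{Vo} shows that $\sigma_\eta$ is concentrated on the jump set. For $d=1$ and bounded data, De Lellis--Rivi\`ere \cite{DR} proved concentration under assumptions on the inflection points of the flux. Bianchini--Marconi \cite[Theorem 1]{BM} proved, for every smooth flux, that the dissipation of convex entropies is concentrated on countably many Lipschitz curves. One-dimensional results for solutions with signed entropy production are due to Marconi \cite{Ma} and Ancona--Marconi--Talamini \cite{AMT}.

For $d\ge2$ and a genuinely nonlinear flux, it was shown in \cite{DOW} that there is a rectifiable set $J$ of codimension one on which $u$ has strong one-sided traces, and outside which $u$ has vanishing mean oscillation. Concentration of the dissipation on $J$ was left open. Silvestre \cite{Si} proved that $u$ is continuous outside $J$ and that the dissipation is supported in $\overline J$. Bianchini--Bonicatto--Marconi \cite{BBM} proved that continuous entropy solutions do not dissipate. The set $\overline J$ can be much larger than $J$; see Ghoshal--Jana \cite{GJ}. Our example dissipates on $\overline J\setminus J$.

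We borrow three ideas. The comparison principle is Kruzhkov's. The corrugations in \S\ref{sec:slopes} are second-order laminates, as in the calculus of variations \cite{Mu}. The description of a monotone solution by ordered graphs that stick together on contact is inspired by Brenier \cite{Br}.

\subsection{Statement of the main theorems}\label{sec:statements}

\begin{theorem}\label{thm:main}
There is an integer $d_0$ with the following property. Let $d\ge d_0$, and let $\eta$ be convex and not of class $C^1$, for instance $\eta(u)=|u|$. Then there are a bounded entropy solution $u$ of \eqref{eq:burgers} with compactly supported initial data, and a compact set $\mathcal K\subset(0,\infty)\times\R^d$, such that
\begin{enumerate}[label=\rm(\roman*)]
\item $u$ is continuous at every point of $\mathcal K${\rm;}
\item $\sigma_\eta(\mathcal K)>0${\rm;}
\item $\sigma_\eta(\mathcal K\cap\Sigma)=0$ for every Borel set $\Sigma$ of $\sigma$-finite $\mathcal H^d$-measure.
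\end{enumerate}
In particular, $\sigma_\eta$ is not concentrated on the jump set, nor on any countably $\mathcal H^d$-rectifiable set.
\end{theorem}

We deduce this from a result on the even part of the equation. Let $D\ge2$, $m=D-1$, $(y,z)\in\R^m\times\R$, and $\g(v)=(v^2,v^4,\dots,v^{2m})$. Consider
\begin{equation}\label{eq:even}
\partial_tu+\dv_y\g(u)+\partial_z(u^{2D})=0 .
\end{equation}
For this equation, nearly all the dissipation in a fixed cylinder can occur at points of continuity.

\begin{theorem}\label{thm:even}
There is an integer $D$ such that, for every $\epsilon\in(0,1)$, there are an entropy solution $u$ of \eqref{eq:even} with $|u|\le1$ and a compact set $K\subset[0,1]^m\times\R$ with the following properties. The solution is continuous with value $0$ at every point of $(0,1)\times K$, and
\[
\sigma_0\big([\tfrac14,\tfrac34]\times K\big)\ \ge\ (1-\epsilon)\,\sigma_0\big([\tfrac14,\tfrac34]\times[0,1]^m\times\R\big)\ >\ 0 .
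\]
\end{theorem}

\begin{remark}
These results have two limitations. First, $d_0=2D-1$ is large, and we do not compute it. Second, for $\eta\in C^2$ one has $\sigma_\eta=\frac12\int\eta''(k)\,\sigma_k\,\dr k$. Concentration for smooth entropies therefore concerns almost every $k$, and our theorems neither prove nor disprove it. They show that concentration cannot hold for every $k$, as it does when $d=1$.
\end{remark}

\section{Standing Shocks and Comparison for Even Fluxes}\label{sec:tools}

From now on, \emph{solution} means a bounded entropy solution of \eqref{eq:even}, and $\FF(v)=(v,\g(v),v^{2D})$. The equation is invariant under the reflection
\begin{equation}\label{eq:reflection}
u(t,y,z)\mapsto-u(t,-y,-z).
\end{equation}

\subsection{Barriers}
Let $O\subset\R^D$ be open. A bounded $\overline u\in C([0,1];L^1_{\rm loc}(O))$ is a \emph{supersolution} if
\[
\dv\big(\mathbf 1_{\{\overline u<k\}}(\FF(k)-\FF(\overline u))\big)\le0\qquad\text{in }(0,1)\times O,\text{ for all }k\in\R.
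\]
Subsolutions are the images of supersolutions under \eqref{eq:reflection}. For a solution $u$ and a supersolution $\overline u$, doubling of variables gives the Kato inequality
\[
\dv\big(\mathbf 1_{\{u>\overline u\}}(\FF(u)-\FF(\overline u))\big)\le0\qquad\text{in }(0,1)\times O;
\]
see \cite{Kr}, and \cite{Ca} for the one-sided form. Testing it with a spatial cutoff gives the following lemma.

\begin{lemma}\label{lem:comparison}
Suppose that $u\le\overline u$ in $O$ at $t=0$, and that $u\le\overline u$ outside a fixed compact subset of $O$ for all $t\in[0,1]$. Then $u\le\overline u$ in $[0,1]\times O$. The reflected statement holds for subsolutions.
\end{lemma}

Consider finitely many ordered functions $X_1\le X_2\le\cdots$. At a given point, a \emph{cluster} is a maximal set of indices for which the values agree. A \emph{lower part} of a cluster is a nonempty initial segment of it. If the functions are locally Lipschitz, then at almost every point the members of a cluster have the same differential.

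\begin{lemma}\label{lem:jump}
Let $v_0<\cdots<v_n$, and let $X_1\le\cdots\le X_n$ be locally Lipschitz functions of $(t,y)$. Suppose that, for {\it a.e.}\ $(t,y)$ and each cluster $\{i,\dots,j\}$, the polynomial
\[
N(v)=v^{2D}-\nabla_yX_i\cdot\g(v)-v\,\partial_tX_i
\]
satisfies $N\ge N(v_{i-1})$ on $[v_{i-1},v_j]$. Then $v_0+\sum_l(v_l-v_{l-1})\mathbf 1_{\{z>X_l\}}$ is a supersolution.
\end{lemma}

\begin{proof}
Let $\overline u$ be this function, and put ${\bf V}(v)=\mathbf 1_{\{v<k\}}(\FF(k)-\FF(v))$. Then $\dv{\bf V}(\overline u)$ is a sum of measures on the graphs. Their densities with respect to $\dr t\,\dr y$ are
\[
\big({\bf V}(v_l)-{\bf V}(v_{l-1})\big)\cdot(-\partial_tX_l,-\nabla_yX_l,1).
\]
Over a cluster, the densities add up to $0$ if $k\le v_{i-1}$, and to $N(v_{i-1})-N(\min\{k,v_j\})\le0$ otherwise.
\end{proof}

We call a datum or a solution \emph{monotone} if it is nondecreasing in $z$. For monotone data, we write $\mathsf d(u_0,\tilde u_0)\le s$ if
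\[
u_0(y,z-s)\le\tilde u_0(y,z)\le u_0(y,z+s)\qquad\text{\it a.e.}
\]
This distance is symmetric and satisfies the triangle inequality. By order preservation and translation invariance, the corresponding solutions are monotone and satisfy the same bound at all times.

\subsection{Admissible slopes and standing shocks}
For $a>0$, let $\mathcal V_a$ be the space of polynomials $(v^2-a^2)^2R(v^2)$ of degree at most $2D$. Let $\C_a\subset\mathcal V_a$ consist of those with $R>0$ on $[0,2a^2]$. This is an open convex cone in $\mathcal V_a$. A polynomial in $v$ is called \emph{monic} if its leading term is $v^{2D}$. We fix a norm on the polynomials of degree at most $2D$.

For a slope $p\in\R^m$, set
\[
N^a_p(v)=v^{2D}-a^{2D}-p\cdot\big(\g(v)-\g(a)\big).
\]
The map $p\mapsto N_p^a$ is an affine bijection onto the monic even polynomials that vanish at $a$. We call $p$ \emph{$a$-admissible} if $N^a_p\in\C_a$. If $\psi$ is Lipschitz on $\R^m$ and $\nabla\psi$ is $a$-admissible {\it a.e.}, then $a\sgn(z-\psi(y))$ is a stationary solution, by Lemma \ref{lem:jump} and its reflection.

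\begin{definition}
Let $G\subset\R^m$ be open and let $\psi$ be continuous on $G$. A monotone solution $u$ has a \emph{standing shock of amplitude $a$ and clearance $c$ along $\psi$ over $G$} if, for all $t\in[0,1]$,
\[
a\le\sgn(z-\psi(y))\,u(t,y,z)\le\tfrac54a\qquad\text{for {\it a.e.}\ $(y,z)$ with $y\in G$, $|z-\psi(y)|<c$.}
\]
\end{definition}

\begin{lemma}\label{lem:dissipation}
If, in addition, $\nabla\psi\equiv p$ in $G$, then $\sigma_0\ge2N_p^a(0)\,\dr t\,\dr y$ on the graph of $\psi$ over $(0,1)\times G$.
\end{lemma}

\begin{proof}
For $|v|\ge a$ we have $\FF_0(v)-\frac12(\FF_a(v)+\FF_{-a}(v))=\sgn(v)\,(0,\g(a),a^{2D})$. Take the divergence near the graph. This shows that $\sigma_0-\frac12(\sigma_a+\sigma_{-a})$ is the measure $2N^a_p(0)\,\dr t\,\dr y$ on the graph.
\end{proof}

\section{Decomposition of Admissible Slopes}\label{sec:slopes}

The first lemma fixes the dimension. Here $\alpha$ ranges over the finite words in the letters $1,2$.

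\begin{lemma}\label{lem:tree}
Let $a_\varnothing=1$ and $a_{\alpha i}=a_\alpha/(i+1)$. There are an integer $D\ge18$ and monic even polynomials $I_\alpha$ such that
\[
I_\alpha=\tfrac12(I_{\alpha1}+I_{\alpha2}),\qquad
I_{\alpha i}(v)=(v^2-a_\alpha^2)^6(v^2-a_{\alpha i}^2)^6R_{\alpha i}(v^2),
\]
where $R_{\alpha i}>0$ on $[0,2a_\alpha^2]$.
\end{lemma}

\begin{proof}
In this proof $x$ is a real variable, and $B_i(x)=(x-(i+1)^{-2})^6$ for $i=1,2$.

\smallskip
{\bf 1}. Choose polynomials $s_1,s_2$ with $B_1s_1+B_2s_2=2$. For the continuous function $k=(s_2-s_1)/(B_1+B_2)$,
\[
s_1+B_2k=s_2-B_1k=\frac2{B_1+B_2}>0 .
\]
Replacing $k$ by a good polynomial approximation on $[0,2]$, we obtain polynomials $r_1,r_2$, positive on $[0,2]$, with $B_1r_1+B_2r_2=2$.

Fix $n\ge12$ with $\deg r_i\le n-7$. By division modulo $B_2$, every polynomial of degree at most $n-1$ equals $B_1e_1+B_2e_2$, where $e_1,e_2$ have degree at most $n-7$ and depend linearly on it. Let $F$ have degree at most $n$, with $x^n$-coefficient $\phi$. Apply the preceding decomposition to $2(F-1)-\phi x^{n-6}(B_1+B_2)$, and put $F_i=r_i+e_i+\phi x^{n-6}$. Then
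\[
F=\tfrac12(B_1F_1+B_2F_2),
\]
and each $B_iF_i$ has $x^n$-coefficient $\phi$.

Let $\mathcal U$ be the set of such $F$ for which all coefficients of $F-1$ lie in $[-\eps_0,\eps_0]$. For small $\eps_0$, we have $F_i>0$ on $[0,2]$ whenever $F\in\mathcal U$.

\smallskip
{\bf 2}. Call a polynomial $f$ \emph{flat at scale $a$} if $f(0)>0$ and $f(a^2x)/f(0)\in\mathcal U$. It is then flat at all smaller scales. By compactness of $\mathcal U$, there is $n_0\ge1$ such that $(x-1)^6F_i(x)$ is flat at scale $2^{-n_0}$ for all $F\in\mathcal U$ and $i=1,2$.

We construct $I_\alpha$ in the form
\[
I_\alpha(v)=(v^2-a_\alpha^2)^6f_1(v^2)\cdots f_{n_0}(v^2),
\]
where $f_l$ has degree exactly $n$, is positive on $[0,2a_\alpha^2]$, and is flat at scale $2^{1-l}a_\alpha$. Thus $D=6+nn_0$. For the empty word, take $f_l=(x+C)^n$ with $C$ large.

Given $I_\alpha$, write $f_1(x)=f_1(0)F(x/a_\alpha^2)$ with $F\in\mathcal U$. Define $I_{\alpha i}$ by replacing $F$ with $B_iF_i$. These polynomials are monic and satisfy the stated identities. Moreover, $I_{\alpha i}$ has the inductive form. Its factors are $f_2,\dots,f_{n_0}$, followed by a positive multiple of $(x-a_\alpha^2)^6F_i(x/a_\alpha^2)$. They have the required positivity and flatness because $a_{\alpha i}\le a_\alpha/2$.
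\end{proof}

The second lemma realizes such a decomposition by a graph. It is important that the facets $G_i$ are fixed before their exact slopes are chosen.

\begin{lemma}\label{lem:laminate}
Let $E\subset\R^m$ be nonempty, bounded and open, let $c>0$, and let $0<\delta<\frac12$. Let $p$ be $a$-admissible. Let $P_1\ne P_2$ be monic elements of $\overline{\C_a}\setminus\C_a$ such that
\[
N^a_p-\tfrac{1-\delta}2(P_1+P_2)\in\C_a .
\]
Then there are $r>0$ and disjoint open sets $G_1,G_2\Subset E$, with $|G_i|\ge\frac{1-2\delta}2|E|$, having the following property. For any $a$-admissible slopes $\tilde p_i$ with $\|N^a_{\tilde p_i}-P_i\|<r$, there is a Lipschitz function $\omega:\R^m\to[-c,c]$ such that $p+\nabla\omega$ is $a$-admissible {\it a.e.}\ and equals $\tilde p_i$ in $G_i$.
\end{lemma}

\begin{proof}
Write the displayed polynomial as $\delta Q_0$. Then $Q_0$ and $Q_i:=(1-\delta)P_i+\delta Q_0$ are monic elements of $\C_a$, and $N^a_p=\frac12(Q_1+Q_2)$. Let $q_i$ be the slope with $N^a_{q_i}=Q_i$.

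Take a sawtooth function $\omega_0$ with gradients $\pm(q_1-p)$. Then $p+\nabla\omega_0=q_i$ on a periodic union $\Sigma_i$ of open slabs. For a small period, $|\omega_0|\le c/2$ and $|\Sigma_i\cap E|>\frac{1-\delta}2|E|$.

Let $\varsigma$ be the $1$-periodic function with $\varsigma(0)=0$, slope $1$ on $(0,1-\delta)$, and slope $-(1-\delta)/\delta$ on $(1-\delta,1)$. On $\Sigma_i$, define
\[
\omega=\omega_0+\min\Big\{h\,\varsigma\big((\tilde p_i-q_i)\cdot y/h\big),\ \vartheta\dist(y,\partial\Sigma_i)\Big\}.
\]
At almost every point of $\Sigma_i$, the slope $p+\nabla\omega$ is one of
\[
\tilde p_i,\qquad \frac{q_i-(1-\delta)\tilde p_i}{\delta},\qquad q_i\pm\vartheta\frac{q_1-p}{|q_1-p|}.
\]
The corresponding polynomials lie in $\mathcal V_a$. The second is close to $Q_0$ if $r$ is small, and the third is close to $Q_i$ if $\vartheta$ is small. So all these slopes are $a$-admissible.

To fix $h$ and $G_i$, use in the formula the slope of $P_i$ in place of $\tilde p_i$. It differs from $q_i$, since $P_i\notin\C_a$. Consider the open subset of $E\cap\Sigma_i$ where the first entry of the minimum is strictly smaller and the argument of $\varsigma$ lies in $(0,1-\delta)+\Z$. Its measure tends to $(1-\delta)|E\cap\Sigma_i|$ as $h\to0$. Fix a small $h<c/2$, and choose $G_i$ compactly contained in this set with the required measure. The two strict conditions persist on $\overline{G_i}$ for nearby slopes, so it remains only to decrease $r$.
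\end{proof}

\section{Splitting of a Standing Shock I: Statement and a Periodic Profile}\label{sec:profile}

\subsection{The splitting theorem}

\begin{theorem}\label{thm:split}
Let $0<2b\le a\le1$, let $\delta,c,r\in(0,1)$, and let $G\subset\R^m$ be nonempty, bounded and open. Let
\[
P(v)=(v^2-a^2)^6(v^2-b^2)^2R(v^2)
\]
be monic, with $R>0$ on $[0,2a^2]$. For every sufficiently small $s>0$, there are an $a$-admissible slope $p$, a $b$-admissible slope $p'$, a number $c'\in(0,s)$, an open set $E\subset G$, and a function $\Psi:E\to[-s,s]$ such that
\[
\|N^a_p-P\|<r,\qquad\|N^b_{p'}-P\|<r,\qquad|E|\ge(1-\delta)|G|,\qquad\nabla\Psi\equiv p'-p,
\]
and the following holds.

Let $u$ be a monotone solution with a standing shock of amplitude $a$ and clearance $c$ along $\psi$ over $G$, where $\nabla\psi\equiv p$. Let $\omega:\R^m\to[-c',c']$ be Lipschitz, with $p'+\nabla\omega$ being $b$-admissible {\it a.e.} Then there is a monotone datum $\tilde u_0$ such that
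\begin{enumerate}[label=\rm(\roman*)]
\item $\tilde u_0=u_0$ outside $G\times\R$, and $\mathsf d(\tilde u_0,u_0)\le s${\rm;}
\item every monotone solution $\hat u$ with $\mathsf d(\hat u_0,u_0)\le s$ and $\hat u_0=\tilde u_0$ in $G\times\R$ has a standing shock of amplitude $b$ and clearance $c'$ along $\psi+\Psi+\omega$ over $E$.
\end{enumerate}
\end{theorem}

The barriers in the proof have seven jumps, numbered upwards. Jump $4$ is the new standing shock, jumps $3$ and $5$ are its strong neighbors, and jumps $1,2,6,7$ are weak. In this section we construct the graphs with indices $1,2,3,5,6,7$, as functions of $t$ and of two variables $(\xi,\theta)$.

\subsection{Definition of the profile}
Fix $0<\kappa\le\frac18$, $W\ge10$, and $0<w\le1$. Set
\[
\nu=1/W,\qquad\Lambda=2W+43,\qquad\Delta=\Lambda-12 .
\]
The parameter $\lambda>0$ will be small. Constants in $O(\cdot)$ depend only on $\kappa,W,w$.

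We call the intervals $[(\frac12-\nu)w,(\frac12+\nu)w]+w\Z$ the \emph{risers}. Let $\chi$ be the odd continuous function that vanishes for $|\theta|\le(\frac12-\nu)w$, is affine on each riser, and satisfies $\chi(\theta+w)=\chi(\theta)+1$. Put
\begin{gather*}
\I=[(\tfrac12-3\nu)w,(\tfrac12-2\nu)w],\qquad \I^-=-\I,\qquad \I^+=\I+[-\sqrt\lambda,\sqrt\lambda],\\
H=2\kappa\lambda|\I|,\qquad H'=2\kappa\lambda|\I^+|=H+O(\lambda^{3/2}),\qquad \pi(\theta)=\tfrac\kappa4\dist(\theta,\I+w\Z).
\end{gather*}
Note that $0\le\pi\le\frac1{64}$. Assume $\sqrt\lambda<\nu w$, and define $w$-periodic Lipschitz functions by
\[
f^\pm(\theta)=\frac H2-H'\,\frac{|\I^\pm\cap(-\infty,\theta]|}{|\I^\pm|}+H'\chi(\theta)\qquad\text{for }|\theta|\le\tfrac w2 .
\]
Modulo $w$, we have $f^+>f^-$ on $(\min\I^-,\max\I^+)$. Elsewhere $f^+=f^-$, and their derivative is nonnegative.

The profile is assembled from the following functions:
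\begin{align*}
S^\pm&=\lambda\xi+f^\pm(\theta)-\lambda^{3/2},& T_0&=\tfrac12(\xi+W+6)-t,\\
h^+&=-\lambda W+f^+(\theta)+\pi(\theta)-\lambda^2\xi,& h^-&=\lambda W+f^-(\theta)-\pi(-\theta)+\lambda^2\xi,\\
M_l&=-\lambda W-(\xi+W),& M_r&=\lambda W-(1-\lambda^2)(\xi-W),\\
U&=h^++(1+4\lambda^2)(h^+-M_l),& L&=h^-+(1-2\lambda^2)(h^--M_r),\\
U_*&=U(\xi+\Lambda,\theta)-\Delta,& L_*&=L(\xi-\Lambda,\theta)+\Delta,\\
T&=\min\{U_*,T_0,M_l\},& V&=(W+22-\xi)L_*+(\xi-W-21)U .
\end{align*}
For $|\xi|\le2\Lambda$ and small $\lambda$,
\begin{equation}\label{eq:UL}
\begin{gathered}
U=\xi+W+2\pi(\theta)+O(\lambda),\qquad L=\xi-W-2\pi(-\theta)+O(\lambda),\\
U_*=U+12+O(\lambda),\qquad L_*=L-12+O(\lambda),\\
\partial_\xi U\ge1+\lambda^2,\qquad\partial_\xi L=1-\lambda^2,\qquad|\partial_\theta U|,\,|\partial_\theta L|\le\kappa .
\end{gathered}
\end{equation}

Write $[f]=\max\{M_l,\min\{f,M_r\}\}$. For $t\in[0,1]$, we define $Y_i$ on four zones.

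\smallskip
\noindent\emph{Zone A}, $-W-21\le\xi\le-W-1$:
\[
Y_1=L,\qquad Y_2=\min\{T,S^-,h^-\},\qquad Y_3=Y_5=Y_6=Y_7=T .
\]
\emph{Zone B}, $|\xi|\le W+1$:
\begin{gather*}
Y_1=\min\{L,Y_2\},\qquad Y_2=\min\{M_r,S^-,h^-\},\qquad Y_3=[S^-],\\
Y_5=[S^+],\qquad Y_6=[\max\{S^+,h^+\}],\qquad Y_7=\max\{M_l,U\}.
\end{gather*}
\emph{Zone C}, $W+1\le\xi\le W+21$:
\[
Y_1=Y_2=Y_3=Y_5=Y_6=\max\{M_r,L_*\},\qquad Y_7=U .
\]
\emph{Zone D}, $W+21\le\xi\le W+22$:
\[
Y_1=L_*,\qquad Y_2=Y_3=Y_5=Y_6=V,\qquad Y_7=U .
\]
The zones have total length $\Lambda$. We extend the profile by $Y_i(t,\xi+\Lambda,\theta)=Y_i(t,\xi,\theta)+\Delta$.

Zone B contains the gap between graphs $3$ and $5$. Contact with graph $2$ over $\I^-$ opens this gap, and contact with graph $6$ over $\I$ closes it. The other zones bring the weak jumps into position. Only the piece $T_0$ moves in time.

\subsection{Properties of the profile}
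Let $\mu_i>0$ be arbitrary numbers with $\mu_3\ge2\kappa$. Define
\begin{equation}\label{eq:di}
d_7Y=\kappa(1-\partial_\xi Y),\qquad d_6Y=2\kappa\,\partial_\xi Y,\qquad d_5Y=\partial_\theta Y,\qquad d_{8-i}=-d_i .
\end{equation}

\begin{lemma}\label{lem:profile}
For small $\lambda$, the functions $Y_i$ are Lipschitz, nondecreasing in $i$, and nonincreasing in $t$. They have the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item At almost every point, every lower part $\mathcal J$ of a cluster satisfies
\[
\sum_{i\in\mathcal J}(\mu_i\partial_tY_i+d_iY_i)\le
\begin{cases}-\kappa\lambda^2&\text{if }\mathcal J\cap\{3,5\}=\varnothing,\\ O(\lambda^{3/2})&\text{otherwise.}\end{cases}
\]
\item $Y_i(0,\xi,\theta)+Y_{8-i}(0,-\xi,-\theta)\le O(\lambda^{3/2})$.
\item $|Y_i-\frac\Delta\Lambda\xi|\le2\Lambda$. If $\theta$ lies in a riser, then $Y_3=Y_5$. If $|\xi|\le W-1$, then $Y_3=S^-$ and $Y_5=S^+$.
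\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1}. We begin with four facts that hold in Zone B.
\begin{enumerate}[label=(\alph*)]
\item Either $U>h^+>M_l$ or $U\le h^+\le M_l$. Either $L<h^-<M_r$ or $L\ge h^-\ge M_r$.
\item If $S^+>M_l$, then $S^+<U$.
\item If $S^+\ge h^+$, then $\theta\in\I^++w\Z$.
\item If $\theta\in\I^-+w\Z$ and $S^-\le M_r$, then $S^-<h^-$.
\end{enumerate}
Fact (a) is immediate from the definitions. For (b) and (c), we use
\[
S^+-h^+=\lambda(\xi+W)+\lambda^2\xi-\lambda^{3/2}-\pi(\theta).
\]
If $\xi+W\le\lambda^{3/4}$, this is negative, and (b) follows from (a). If $\xi+W>\lambda^{3/4}$, then $U-S^+\ge\xi+W-O(\lambda)>0$. In (c), the hypothesis gives $\pi(\theta)=O(\lambda)$, so $\theta$ is within $\sqrt\lambda$ of $\I+w\Z$. In (d), the hypotheses give $\xi-W\le O(\lambda)$, and so
\[
h^--S^-=\lambda(W-\xi)+\lambda^2\xi+\lambda^{3/2}>0 .
\]

By \eqref{eq:UL}, $T=U_*$ at the left end of Zone A and $T=M_l$ at its right end. Likewise, $\max\{M_r,L_*\}$ equals $M_r$ at the left end of Zone C and $L_*$ at its right end. Hence the definitions match at all four interfaces. The ordering in $i$ follows from (a)--(b) in Zone B, and from \eqref{eq:UL} elsewhere. Monotonicity in $t$ and assertion (iii) are read off from the definitions.

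\smallskip
{\bf 2}. We prove (i) in Zones A, C and D. The time derivatives are nonpositive, so they may be dropped. Let $\mathsf p$ and $\mathsf q$ denote the $\xi$- and $\theta$-derivatives of the cluster in question. Then
\[
d_1=-\kappa(1-\mathsf p),\qquad d_2=-2\kappa\mathsf p,\qquad d_1+d_2=-\kappa(1+\mathsf p).
\]
By \eqref{eq:UL}, a cluster $\{1\}$ on $L$ or $L_*$ satisfies (i), and so does a cluster $\{7\}$ on $U$.

In Zone A we have $Y_1<Y_2$. Since $M_l>h^-$ there, $Y_2$ is one of $U_*,T_0,S^-,h^-$. All of these have $\mathsf p\ge\lambda^2$, so the lower part $\{2\}$ satisfies (i). For the cluster containing $3$, there are three cases.
\begin{itemize}
\item $T=U_*$. Then $U_*\le T_0$ forces $T\le-5$, so the cluster is $\{2,3,5,6,7\}$. The successive sums are $-2\kappa\mathsf p$, $-2\kappa\mathsf p-\mathsf q$, $-2\kappa\mathsf p$, $0$, $\kappa(1-\mathsf p)$. They are nonpositive, because $\mathsf p\ge1$ and $|\mathsf q|\le\kappa$.
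\item $T=T_0$. The only positive terms are $d_6=\kappa$ and $d_7=\kappa/2$. They are outweighed by $\mu_3\partial_tT_0\le-2\kappa$.
\item $T=M_l$. The cluster is $\{3,5,6,7\}$, and the sums are $0,0,-2\kappa,0$.
\end{itemize}

In Zone C the remaining cluster is $\{1,2,3,5,6\}$. On $M_r$ we have $\mathsf p=-1+\lambda^2$ and $\mathsf q=0$, so all the sums are at most $-\kappa\lambda^2$. On $L_*$ we have $\mathsf p=1-\lambda^2$, so $d_1=-\kappa\lambda^2$. The successive sums over $2,3,5,6$ are then $-2\kappa\mathsf p$, $-2\kappa\mathsf p-\mathsf q$, $-2\kappa\mathsf p$, $0$, all nonpositive.

In Zone D the remaining cluster is $\{2,3,5,6\}$. It has $\mathsf p\ge1$ and $|\mathsf q|\le\kappa$, and the same four sums appear.

\smallskip
{\bf 3}. We prove (i) in Zone B. We discard the null set where two building blocks with different $\xi$-slopes agree.

If $Y_1<Y_2$, then $Y_1=L$, and (a) shows that $Y_2$ is $S^-$ or $h^-$. If $Y_1=Y_2$, then $\mathsf p\in\{\lambda,\lambda^2,-1+\lambda^2\}$. In both cases, the lower parts contained in $\{1,2\}$ satisfy (i). Moreover, when $Y_2=S^-$, the indices below $3$ in the cluster of $2$ contribute at most $-2\kappa\lambda$ in total.

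If $U>M_l$, then $\{7\}$ is a cluster on $U$, by (a)--(b). Otherwise $3,5,6,7$ all lie on $M_l$. If $Y_6>Y_5$, then $\{6\}$ is a cluster on $h^+$ or $M_r$, so $d_6\le-2\kappa\lambda^2$.

It remains to treat the clusters that contain $3$ or $5$. On $M_l$ and on $M_r$ we have $d_3=d_5=0$ and $d_6<0$. The index $7$ can occur only on $M_l$, where $d_6+d_7=0$. So (i) holds on these two pieces. Now let the cluster lie on $S^-$ or $S^+$, strictly between $M_l$ and $M_r$. It does not contain $7$.
\begin{itemize}
\item Suppose $f^+(\theta)=f^-(\theta)$. The cluster contains both $3$ and $5$, with $d_3\le0$ and $d_3+d_5=0$. By (c), almost everywhere it does not contain $6$.
\item Suppose $f^+>f^-$ and the cluster lies on $S^-$. Its largest index is $3$. Outside $\I^-+w\Z$ we have $d_3=0$. On $\I^-+w\Z$ we have $d_3=2\kappa\lambda+O(\lambda^{3/2})$, and $Y_2=S^-$ by (d). The sum is therefore at most $O(\lambda^{3/2})$.
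\item Suppose $f^+>f^-$ and the cluster lies on $S^+$. Its least index is $5$, and $d_5\le0$. If it contains $6$, then (c) gives $d_5=-2\kappa\lambda=-d_6$.
\end{itemize}

\smallskip
{\bf 4}. To prove (ii), let $t=0$. Write $\check f(\xi,\theta)=-f(-\xi,-\theta)$, and use $\approx$ for equality up to $O(\lambda^{3/2})$. Then
\[
\check S^-\approx S^+,\quad\check h^-\approx h^+,\quad\check M_r\approx M_l,\quad\check L\approx U,\quad\check L_*\approx U_* .
\]
We must show that $Y_i\le\check Y_{8-i}+O(\lambda^{3/2})$.

The reflection preserves Zone D modulo $\Lambda$, and there $\check Y_{8-i}\approx Y_i$. In Zone C, $\check Y_1\approx U$. For $i\le6$ we have there $\check Y_{8-i}\ge\check T\ge\max\{\check U_*,\check M_l\}\approx Y_i$. Zone A follows from Zone C, since (ii) is symmetric. In Zone B,
\begin{gather*}
\check Y_7\approx\min\{M_r,L\},\qquad\check Y_6\approx[\min\{S^-,h^-\}],\qquad\check Y_5\approx Y_3,\qquad\check Y_3\approx Y_5,\\
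\check Y_2\approx\max\{M_l,S^+,h^+\},\qquad\check Y_1\approx\max\{U,M_l,S^+,h^+\}.
\end{gather*}
These six expressions dominate $Y_1,Y_2,Y_3,Y_5,Y_6,Y_7$, respectively.
\end{proof}

\section{Splitting of a Standing Shock II: The Barriers}\label{sec:barriers}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $\kappa=a/8$. The parameters below are fixed in the order
\[
W,\quad\Phi,\quad w,\quad\lambda,\quad\eps,\quad C_1,\quad s .
\]
Each may depend on its predecessors. None depends on $u$, $\psi$ or $\omega$.

\smallskip
{\bf 1}. \emph{Levels and coordinates.} For $0<\eps\le a/8$, let $\gamma_0<\cdots<\gamma_7$ be the numbers
\[
-a,\quad-a+\eps,\quad-a+2\eps,\quad-b,\quad b,\quad a-2\eps,\quad a-\eps,\quad a .
\]
Put
\[
P_\eps(v)=R(v^2)\prod_{i=0}^7(v-\gamma_i)^2,\qquad\mu_i=\gamma_i-\gamma_{i-1},\qquad e_i=\g(\gamma_i)-\g(\gamma_{i-1}).
\]
Then $P_\eps$ is monic, belongs to $\C_b$, and tends to $P$ as $\eps\to0$. Let $p_\eps$ be the slope with $N^a_{p_\eps}=N^b_{p_\eps}=P_\eps$. We have $\mu_3=\mu_5\ge2\kappa$, $e_4=0$, and $e_{8-i}=-e_i$. As $\eps\to0$, the vector $e_5$ stays bounded, while $e_6,e_7\to0$.

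By Hermite interpolation of degree $5\le m$ in the variable $v^2$, there are linear forms $\theta,\xi,\zeta$ on $\R^m$ with the following values:
\[
\begin{array}{c|ccccc}
 & e_5&e_6&e_7&\g'(b)&\g'(a)\\ \hline
\theta&1&0&0&-1&0\\
\xi&0&2\kappa&-\kappa&0&0\\
\zeta&0&0&\kappa&0&0
\end{array}
\]
Comparing with \eqref{eq:di}, we see that $e_i\cdot\nabla_y\big(Y(t,\xi,\theta)+\zeta\big)=d_iY$ for $i\ne4$.

Set
\[
C_0=2\Lambda+2,\qquad\tau=s/C_0,\qquad\ell=\tfrac\Delta\Lambda\,\xi+\tfrac1w\,\theta+\zeta,
\]
and define
\[
p=p_\eps+\tau\nabla\ell,\qquad p'=p_\eps+\tau\nabla(\lambda\xi+\zeta).
\]
Then $N^a_p=P_\eps+\tau\,\ell(\g(a)-\g(v))$ belongs to $\mathcal V_a$. At $v=a-\eps$, $a-2\eps$ and $b$, the coefficient of $\tau$ equals
\[
\kappa(1-\tfrac\Delta\Lambda),\qquad\kappa(1+\tfrac\Delta\Lambda),\qquad\kappa(1+\tfrac\Delta\Lambda)+\tfrac1w,
\]
respectively. These numbers are positive, so $p$ is $a$-admissible for small $\tau$. Also $N^b_{p'}\in\mathcal V_b$ tends to $P_\eps$ as $\tau\to0$, so $p'$ is $b$-admissible. Both polynomials are within $r$ of $P$ once $\eps$, and then $\tau$, are small.

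\smallskip
{\bf 2}. \emph{Localization.} Choose an open set $G_0\Subset G$ and $W\ge10$ such that
\[
\varrho_0|G_0|>(1-\delta)|G|,\qquad\text{where }\varrho_0=(1-8\nu)\frac{2W-2}\Lambda .
\]
Let $\Phi:\R^m\to[0,3C_0]$ be smooth, zero near $\overline{G_0}$, and equal to $3C_0$ outside a compact subset of $G$. Define
\[
\varphi(y)=\Phi\big(y+(w\chi(\theta)-\theta)\,e_5\big),\qquad\theta=\theta(y).
\]
Since $|w\chi(\theta)-\theta|\le w$, we can choose $w$, uniformly in $\eps$, so that the following hold:
\begin{itemize}
\item $w|e_5|\,\|\nabla\Phi\|_\infty\le1$;
\item $\varphi=0$ within distance $w|\g'(b)|$ of $G_0$;
\item $\varphi=3C_0$ outside a compact set $G'\subset G$.
\end{itemize}
The chain rule gives
\begin{equation}\label{eq:phi}
e_5\cdot\nabla(\chi(\theta)-\varphi)=\chi'(\theta)(1-w\,e_5\cdot\nabla\Phi)\ge0,\qquad
|e_i\cdot\nabla(\chi(\theta)-\varphi)|\le C\eps\quad(i=6,7),
\end{equation}
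with $C$ independent of $\eps$. The first expression vanishes off the risers.

For $(n,j)\in\Z^2$, let
\[
E_{nj}=\big\{y\in G_0:\ |\xi-n\Lambda|<W-1,\ |\theta-jw|<(\tfrac12-4\nu)w\big\}.
\]
Only finitely many of these sets are nonempty. Consider a parallelogram contained in $G_0$, with edges $we_5$ and $\frac\Lambda{2\kappa}e_6$. The union of the $E_{nj}$ occupies the proportion $\varrho_0$ of it. The edges tend to zero with $w$ and $\eps$. By Fubini's theorem, we may therefore assume that $|\bigcup E_{nj}|>(1-\delta)|G|$.

\smallskip
{\bf 3}. \emph{The seven graphs.} For $i\ne4$, define
\begin{align*}
Z_i^-(t,y)&=Y_i(t,\xi,\theta)+\chi(\theta)+\zeta-\varphi-\lambda^{5/4}(1+t),\\
Z_i^+(t,y)&=-Y_{8-i}(t,-\xi,-\theta)+\chi(\theta)+\zeta+\varphi+\lambda^{5/4}(1+t).
\end{align*}

To insert the middle graph, let $\Pi y=y+\theta(y)\g'(b)$ be the projection onto $\{\theta=0\}$ along $\g'(b)$. Consider the cylinders
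\[
\Omega_{nj}=\big\{y:\ \Pi y\in\Pi E_{nj},\ |\theta-jw|<(\tfrac12-\nu)w\big\}.
\]
They are disjoint. In $\Omega_{nj}$ we have $\varphi=0$ and $|\xi-n\Lambda|<W-1$. There we put
\[
A=n\Delta+\lambda(\xi-n\Lambda)+j+\zeta,\qquad\rho=C_1\dist\big(\Pi y,\partial(\Pi E_{nj})\big)-H,
\]
where the boundary is taken in $\{\theta=0\}$.

In $\Omega_{nj}$, Lemma \ref{lem:profile}(iii) gives $Z_3^\pm=A+f^-+O(\lambda^{5/4})$ and $Z_5^\pm=A+f^++O(\lambda^{5/4})$. Recall that $H$ is a fixed multiple of $\lambda$. For small $\lambda$, it follows that
\begin{equation}\label{eq:gap}
\begin{aligned}
&A-H<Z_3^\pm\le Z_5^\pm<A+H&&\text{in }\overline{\Omega_{nj}},\\
&Z_3^\pm\le A-\tfrac38H,\qquad Z_5^\pm\ge A+\tfrac38H&&\text{in }E_{nj}.
\end{aligned}
\end{equation}

Let ${\rm med}$ denote the median of three numbers. In the cylinders, define
\[
Z_4^-={\rm med}\big(Z_3^-,\,A+\min\{\omega/\tau,\rho\},\,Z_5^-\big),\qquad
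Z_4^+={\rm med}\big(Z_3^+,\,A+\max\{\omega/\tau,-\rho\},\,Z_5^+\big).
\]
Elsewhere, set $Z_4^-=Z_3^-$ and $Z_4^+=Z_5^+$. At each boundary point of a cylinder, either $\rho=-H$ or $Z_3^\pm=Z_5^\pm$. So the definitions match, and $Z_4^\pm$ are Lipschitz.

Both families are ordered in $i$. For small $\lambda$, Lemma \ref{lem:profile}(ii)--(iii) gives, for all seven indices,
\begin{equation}\label{eq:order}
Z_i^-(0,\cdot)\le Z_i^+(0,\cdot),\qquad Z_i^--\ell\le C_0-\varphi,\qquad Z_i^+-\ell\ge\varphi-C_0 .
\end{equation}

Let $E=\bigcup\{y\in E_{nj}:\rho>H\}$, with $C_1$ so large that $|E|\ge(1-\delta)|G|$. Set $c'=\tau H/8$ and $\Psi=\tau(A-\ell)$. Then $\nabla\Psi=p'-p$ in $E$. Also $|\Psi|\le s$, by \eqref{eq:gap}--\eqref{eq:order}. Since $|\omega|\le c'$,
\begin{equation}\label{eq:pinch}
Z_4^-=Z_4^+=A+\omega/\tau\qquad\text{in }E .
\end{equation}

Finally, let $X_i^\pm=\psi+\tau(Z_i^\pm-\ell)$. Put
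\[
v_3=-b,\qquad v_7=\tfrac54a,\qquad v_i=\gamma_i+\tau^{2/3}\quad\text{for the other }i\in\{0,\dots,7\}.
\]
In $O=\{(y,z):y\in G,\ |z-\psi(y)|<c/2\}$, let $\overline u$ be the step function with values $v_0,\dots,v_7$ and graphs $X_i^-$. Let $\underline u$ be the step function with values $-v_7,\dots,-v_0$ and graphs $X_i^+$. By \eqref{eq:order}, $\underline u\le\overline u$ at $t=0$.

\smallskip
{\bf 4}. \emph{The function $\overline u$ is a supersolution for small $\tau$.} We check the hypothesis of Lemma \ref{lem:jump} for a cluster $\{i,\dots,j\}$ of the $Z^-_l$.

Suppose first that the cluster is $\{4\}$. Then $y$ lies in a cylinder, $\partial_tX_4^-=0$, and $\nabla X_4^-$ is $p'+\nabla\omega$ or $p'+\tau\nabla\rho$. The first slope is $b$-admissible by hypothesis. The second is $b$-admissible for small $\tau$, because $\rho$ is constant along $\g'(b)$ and $P_\eps\in\C_b$. Hence $N\ge N(-b)$ on $[-b,v_4]$.

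For any other cluster, the differential is that of some $Z_l^-$ with $l\ne4$. Up to an additive constant,
\[
N=P_\eps-\tau\Gamma,\qquad\Gamma(v)=v\,\partial_tZ^-_i+\nabla Z^-_i\cdot\g(v),
\]
and the coefficients of $\Gamma$ are bounded independently of $\tau$ and $\omega$. For $l\ne4$ in the cluster,
\[
\Gamma(\gamma_l)-\Gamma(\gamma_{l-1})=\mu_l\partial_tY_l+d_lY_l-\mu_l\lambda^{5/4}+e_l\cdot\nabla(\chi(\theta)-\varphi).
\]
For $l=4$, this difference is at most $-2b\lambda^{5/4}$.

Consider the last term in the display, using \eqref{eq:phi}. It is at most $C\eps$ for $l=1,2,6,7$, and it is nonpositive for $l=3$. For $l=5$ it is nonzero only on the risers. There $3$ belongs to the same cluster, and the two terms cancel.

Now sum over $l$ and apply Lemma \ref{lem:profile}(i). Take $\lambda$ so small that $2\kappa\lambda^{5/4}$ dominates the error $O(\lambda^{3/2})$, and then take $\eps$ small compared with $\lambda^2$. We obtain $\beta_0\in(0,\lambda^{5/4})$, independent of $\tau$ and $\omega$, such that
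\begin{equation}\label{eq:strict}
\Gamma(\gamma_l)-\Gamma(\gamma_{i-1})\le-\beta_0\qquad\text{for }i\le l\le j .
\end{equation}
If $i=4$, then $y$ lies in a cylinder and the cluster contains $5$. In that case
\begin{equation}\label{eq:sonic}
\Gamma'(-b)=\partial_tZ_5^--\g'(b)\cdot\nabla Z_5^-=-\lambda^{5/4}+(f^+)'(\theta)\le-\beta_0 .
\end{equation}

Choose disjoint intervals around $\gamma_0,\dots,\gamma_7$, independent of $\tau$, on which $P_\eps''\ge c_1>0$ and on which $\Gamma$ and $\Gamma'$ oscillate by less than $\beta_0/4$. Let $v\in[v_{i-1},v_j]$. There are three cases.
\begin{itemize}
\item $v$ lies in the interval around $\gamma_{i-1}$. Then $N'\ge0$ on $[v_{i-1},v]$. For $i\ne4$ this holds because $P_\eps'\ge c_1\tau^{2/3}$ there. For $i=4$ it follows from $P_\eps'\ge0$ and \eqref{eq:sonic}.
\item $v$ lies in the interval around $\gamma_l$, with $i\le l\le j$. By \eqref{eq:strict},
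\[
N(v)-N(v_{i-1})\ge-P_\eps(v_{i-1})+\tfrac12\tau\beta_0\ge-C\tau^{4/3}+\tfrac12\tau\beta_0>0 .
\]
\item $v$ lies in none of the intervals. Then $P_\eps(v)$ is bounded below by a positive constant, and the other terms are at most $C\tau$.
\end{itemize}
So $\overline u$ is a supersolution.

The reflection \eqref{eq:reflection} turns $\underline u$ into the function $\overline u$ built from $-G$, $-G_0$, $\Phi(-y)$, $-\psi(-y)$ and $-\omega(-y)$. These satisfy the same hypotheses. Hence $\underline u$ is a subsolution.

\smallskip
{\bf 5}. \emph{Comparison.} Assume $s<c/4$, and let $\hat u$ be any monotone solution with $\mathsf d(\hat u_0,u_0)\le s$. In $[0,1]\times O$, we then have
\[
|\hat u|\le\tfrac54a,\qquad\hat u\le-a\ \text{ for }z<\psi-s,\qquad\hat u\ge a\ \text{ for }z>\psi+s .
\]
Thus $\hat u\le\overline u$ wherever $z<\psi-s$ or $z>X_7^-$. By \eqref{eq:order}, $X_7^-\le\psi+s$ in $G$, and $X_7^-\le\psi-2s$ outside $G'$. Together with the reflected argument, this gives
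\begin{equation}\label{eq:trap}
\underline u\le\hat u\le\overline u
\end{equation}
outside the compact subset $O'=\{y\in G',\ |z-\psi(y)|\le s\}$ of $O$.

Define
\[
\tilde u_0={\rm med}\big(\underline u(0,\cdot),\,u_0,\,\overline u(0,\cdot)\big)\ \text{ in }O,\qquad\tilde u_0=u_0\ \text{ elsewhere.}
\]
Applying \eqref{eq:trap} to $u$ itself shows that $\tilde u_0=u_0$ outside $O'$. In particular, $\tilde u_0$ is monotone. In $O'$, the bound $\underline u\le a$ gives $\tilde u_0(y,z)\le\max\{a,u_0(y,z)\}\le u_0(y,z+s)$. The lower bound is symmetric. This proves (i).

If $\hat u_0=\tilde u_0$ in $G\times\R$, then Lemma \ref{lem:comparison} extends \eqref{eq:trap} to all of $[0,1]\times O$. Over $E$, both middle graphs equal $\psi':=\psi+\Psi+\omega$, by \eqref{eq:pinch}. The other graphs are at distance at least $2c'$ from $\psi'$, by \eqref{eq:gap}. Therefore
\[
b\le\sgn(z-\psi')\,\hat u\le b+\tau^{2/3}\le\tfrac54b\qquad\text{for }y\in E,\ |z-\psi'(y)|<c' .
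\]
This proves (ii).
\end{proof}

\section{The Cascade and the Proofs of the Main Theorems}\label{sec:cascade}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Take $D$, $a_\alpha$ and $I_\alpha$ from Lemma \ref{lem:tree}. Fix $0<\delta<\frac17$, and let $\delta_j=2^{-j}\delta$.

\smallskip
{\bf 1}. \emph{The inductive hypothesis.} At stage $j$ we have a number $c_j\in(0,1)$. For the words $\alpha$ of length $j$, we also have disjoint open sets $E_\alpha\subset(0,1)^m$, $a_\alpha$-admissible slopes $p_\alpha$, and functions $\psi_\alpha$ on $E_\alpha$ with $\nabla\psi_\alpha\equiv p_\alpha$. They satisfy two conditions.
\begin{enumerate}[label=(\Alph*)]
\item $N^{a_\alpha}_{p_\alpha}-(1-\delta_j)I_\alpha\in\C_{a_\alpha}$.
\item Let $\omega_\alpha:\R^m\to[-c_j,c_j]$ be any Lipschitz functions such that $p_\alpha+\nabla\omega_\alpha$ is $a_\alpha$-admissible {\it a.e.} Then there is a monotone solution that has, for every $\alpha$, a standing shock of amplitude $a_\alpha$ and clearance $c_j$ along $\psi_\alpha+\omega_\alpha$ over $E_\alpha$. If $j\ge1$, its datum is within $\mathsf d$-distance $s_{j-1}$ of that of the solution $u^{(j-1)}$ selected at the previous stage.
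\end{enumerate}

For $j=0$, take $c_0=\delta$, $E_\varnothing=(0,1)^m$, and $\psi_\varnothing=p_\varnothing\cdot y$, where
\[
N^1_{p_\varnothing}=I_\varnothing+\delta(v^2-1)^2 .
\]
Then (A) is clear, and (B) holds with the stationary solution $\sgn(z-\psi_\varnothing-\omega_\varnothing)$.

\smallskip
{\bf 2}. \emph{The inductive step.} For $\beta=\alpha1,\alpha2$, put
\[
P_\beta=I_\beta+\vartheta\,(v^2-a_\alpha^2)^6(v^2-a_\beta^2)^2 .
\]
This polynomial has the form required in Theorem \ref{thm:split}, with $(a,b)=(a_\alpha,a_\beta)$. For small $\vartheta>0$,
\[
N^{a_\alpha}_{p_\alpha}-\tfrac{1-\delta_j}2(P_{\alpha1}+P_{\alpha2})\in\C_{a_\alpha},\qquad P_\beta-(1-\delta_{j+1})I_\beta\in\C_{a_\beta}.
\]
Lemma \ref{lem:laminate}, applied with $c_j$ and $\delta_j$, provides disjoint open sets $G_{\alpha1},G_{\alpha2}\Subset E_\alpha$ and a tolerance $r$.

Apply Theorem \ref{thm:split} to each pair $(G_\beta,P_\beta)$, with $c_j$ and $\delta_j$, and with a common value $s=s_j\le c_j/8$. Denote its outputs $p,p',E,\Psi$ by $\tilde p_\beta,p_\beta,E_\beta,\Psi_\beta$. Let $c_{j+1}<s_j$ be the least of the numbers $c'$. By decreasing $r$ beforehand, we ensure that (A) holds at stage $j+1$, and that
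\begin{equation}\label{eq:rate}
N^{a_\alpha}_{\tilde p_\beta}(0)\ge(1-\delta)I_\beta(0).
\end{equation}

Lemma \ref{lem:laminate} now gives functions $\omega_\alpha$ with $p_\alpha+\nabla\omega_\alpha=\tilde p_\beta$ in $G_\beta$. Let $u^{(j)}$ be the solution given by (B) for these functions. Put $\psi_\beta=\psi_\alpha+\omega_\alpha+\Psi_\beta$.

To verify (B) at stage $j+1$, let the functions $\omega_\beta$ be given. Modify the datum of $u^{(j)}$ over each of the disjoint sets $G_\beta$ as in Theorem \ref{thm:split}. The resulting datum is within distance $s_j$ of the original one. So Theorem \ref{thm:split}(ii) applies over all the $G_\beta$ at once.

\smallskip
{\bf 3}. \emph{The limit.} Since $s_{j+1}\le s_j/8$, we have $\sum_{i\ge j}s_i\le c_j/4$. Every $u^{(j)}$ lies between two translates of $u^{(0)}$, so $|u^{(j)}|\le1$. For such monotone data, $\mathsf d(u_0,\tilde u_0)\le s$ implies $\int|u_0-\tilde u_0|\,\dr z\le4s$. Hence $u^{(j)}$ converges in $L^1_{\rm loc}$ to a monotone solution $u$, and $\mathsf d(u_0,u_0^{(j)})\le c_j/4$.

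Define compact sets
\[
K_j=\bigcup_{|\alpha|=j}\Big\{(y,z):\ y\in\overline{G_{\alpha1}}\cup\overline{G_{\alpha2}},\ \ |z-\psi_\alpha(y)-\omega_\alpha(y)|\le\tfrac12c_j\Big\}.
\]
They decrease, because $E_\beta\subset G_\beta$ and $s_j+\frac32c_{j+1}\le\frac12c_j$. Let $K=\bigcap_jK_j$.

For $t\in[0,1]$ and $|\alpha|=j$, comparison with $u^{(j)}$ gives
\[
|u|\le\tfrac54a_\alpha\le\tfrac54\,2^{-j}\qquad\text{\it a.e.}\text{ in }\big\{y\in E_\alpha,\ |z-\psi_\alpha-\omega_\alpha|<\tfrac34c_j\big\}.
\]
These open sets cover $K_j$. Thus $u$ is continuous with value $0$ at every point of $(0,1)\times K$.

\smallskip
{\bf 4}. \emph{The dissipation.} For $|\beta|=j+1$,
\[
|G_\beta|\ge|E_\beta|\ge2^{-j-1}\prod_{i\le j}(1-3\delta_i)\ge2^{-j-1}(1-6\delta).
\]
By Lemma \ref{lem:tree}, the average of $I_\beta(0)$ over these words is $I_\varnothing(0)>0$. Let $\sigma_0^{(j)}$ denote the dissipation of $|u^{(j)}|$. Lemma \ref{lem:dissipation} and \eqref{eq:rate} give
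\[
\sigma_0^{(j)}\big([\tfrac14,\tfrac34]\times K_i\big)\ge(1-7\delta)I_\varnothing(0)\qquad\text{for }j\ge i .
\]
The nonnegative measures $\sigma_0^{(j)}$ converge weakly${}^*$ to $\sigma_0$, and the mass of a compact set is upper semicontinuous under this convergence. Letting $j\to\infty$ and then $i\to\infty$, we find
\begin{equation}\label{eq:lower}
\sigma_0\big([\tfrac14,\tfrac34]\times K\big)\ge(1-7\delta)I_\varnothing(0)>0 .
\end{equation}

Finally, $u=\sgn(z-p_\varnothing\cdot y)$ wherever $|z-p_\varnothing\cdot y|>2\delta$. As $\delta\to0$, the solutions therefore converge to the planar shock whose slope $p_*$ satisfies $N^1_{p_*}=I_\varnothing$. That shock has dissipation $2I_\varnothing(0)\,\dr t\,\dr y$. Using upper semicontinuity again,
\[
\limsup_{\delta\to0}\sigma_0\big([\tfrac14,\tfrac34]\times[0,1]^m\times\R\big)\le I_\varnothing(0).
\]
Together with \eqref{eq:lower}, this proves the theorem for $\delta$ small.
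\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d\ge d_0:=2D-1$. Identify $(y,z)$ with $(x_1,x_3,\dots,x_{2D-1})$, and extend the solution of Theorem \ref{thm:even} as a constant in the other variables. This gives an entropy solution of \eqref{eq:burgers}, and a compact set of continuity points that has positive $\sigma_0$-measure.

Let $k$ be a point where $\eta'$ jumps, and now write $\FF(v)=(v,v^2,\dots,v^{d+1})$. Then $\FF(v+k)-\FF(k)=B\FF(v)$ for a lower triangular matrix $B$ with unit diagonal. The change of variables $(t,x)\mapsto B(t,x)$ preserves time and volume. So $k+u\circ B^{-1}$ is an entropy solution, and its measure $\sigma_k$ is the image under $B$ of the measure $\sigma_0$ of $u$. Rename this solution $u$, and let $\mathcal K$ be the image of the compact set. By finite speed of propagation, we may cut off the datum outside a large ball without changing $u$ near $\mathcal K$. This gives (i).

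The function $\eta-c|\cdot-k|$ is convex for some $c>0$. Hence $\sigma_\eta\ge c\,\sigma_k$, and (ii) follows.

At a point of $\mathcal K$, subtract the constant $(\eta(k),{\bf q}(k))$ from the field in \eqref{eq:sigma}, and test with a cutoff of $B_r$ supported in $B_{2r}$. This yields
\[
\sigma_\eta(B_r)\le Cr^d\,\|u-k\|_{L^\infty(B_{2r})}=o(r^d).
\]
If a Radon measure has zero upper $d$-density at every point of a Borel set of finite $\mathcal H^d$-measure, then it vanishes on that set \cite[Theorem 2.56]{AFP}. This proves (iii).
\end{proof}

\end{document}
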